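\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{abstract}
The Hamiltonian of $N$ bosons on a line with repulsive contact interaction is a Schr\"odinger operator with Robin boundary conditions on a convex cone in $\R^N$. For a large class of convex traps, we show that its fundamental gap is at least a constant times the speed of sound divided by the size of the gas. The constant depends on neither $N$ nor the strength of the interaction. Among uniformly convex traps, the harmonic one minimises the gap.
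\end{abstract}

\title[The fundamental gap for a trapped Bose gas]{The fundamental gap for an interacting one-dimensional Bose gas in a convex trap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The fundamental gap problem began with van den Berg's work on the free Bose gas \cite{vdB}. For convex potentials and Dirichlet boundary conditions, the sharp lower bound was found by Lavine \cite{Lav} on an interval, and by Andrews and Clutterbuck \cite{AC} in every dimension. Andrews, Clutterbuck and Hauer \cite{ACH} extended Lavine's theorem to Robin conditions; see also \cite{AK}. Higher-dimensional Robin problems are harder, since the ground state need not be log-concave \cite{ACH2}. Log-concavity is known on smooth uniformly convex domains when the parameter is large \cite{CF}.

In this paper we treat the Robin problem which arises when the particles on the line repel each other. This is the Lieb--Liniger gas \cite{LL} in a convex potential, and the dimension is the number of particles. Bounds by the diameter are of little use here. For $N$ particles on an interval of length $L$, they could give no more than $1/(NL^2)$. At fixed density the expected gap is of order $1/L$, the frequency of the slowest sound wave.

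This expectation comes from exactly solvable cases, such as the homogeneous gas \cite{Lieb} and the impenetrable gas \cite{Gir}, and from hydrodynamics and sum rules \cite{MS}. Sum rules bound the gap only from above. In a trap, the ground state energy is well understood \cite{LSY}, and so is the excitation spectrum of Bose gases in the mean-field limit \cite{GS}. We know of no earlier lower bound of the right order which is uniform in the particle number and the coupling.

We use the following notation. A \emph{trap} is a convex function $V\in C^{1,1}_{\rm loc}(\R)$ such that $\min V=0$, $V\to\infty$ at infinity, and $V''$ grows at most polynomially. For $N\ge1$ and $c>0$, let
\begin{equation}\label{H}
H_N=-\Delta+U+2c\sum_{i<j}\delta(x_i-x_j),\qquad U(x)=\sum_{j=1}^NV(x_j),
\end{equation}
be defined on $L^2(\R^N)$ by its quadratic form $q_N$. Its lowest eigenvalue $E_N$ has a positive, symmetric, normalised eigenfunction $\Psi$. We write $\av{h}=\int h\Psi^2\,dx$. On symmetric functions, \eqref{H} is equivalent to the Robin problem
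\[
-\Delta u+Uu=\lambda u\ \text{ in }\mathcal C=\{x_1<\dots<x_N\},\qquad \partial_\nu u=-\tfrac{c}{\sqrt2}\,u\ \text{ on }\partial\mathcal C .
\]
The \emph{fundamental gap} $\Gamma$ is the difference between the first two eigenvalues of this problem. The letter $C$ always denotes a universal constant; in particular it is independent of $N$, $c$ and $V$.

Our first result is sharp for every $N$ and $c$.

\begin{theorem}\label{kohn}
If $V$ is a trap with $V''\ge2\omega^2$, then $\Gamma\ge2\omega$. Equality holds for $V=\omega^2x^2$.
\end{theorem}

Thus in a harmonic trap, Kohn's oscillation of the centre of mass \cite{Kohn} is always a lowest excitation.

When $V''$ vanishes somewhere, the gap has to come from the stiffness of the gas. Let
\[
\eps=E_N/N,\qquad R=|\{V\le\eps\}|.
\]
Physically, $R$ is the size of the gas, $\sqrt\eps$ is the order of the speed of sound, and $\eps^{-1/2}$ is the healing length. We require some of the curvature near the bottom of the trap to be spread over at least a healing length. Let $\kappa\in(0,1]$ be the universal constant fixed in Section~\ref{sec:main}, and let $0<\delta\le1$. We call $V$ \emph{$\delta$-resolved} if there exist $\ell\ge\delta\eps^{-1/2}$ and a probability measure $\mathsf P$ on the closed intervals of length $\ell$ meeting $\{|V'|\le\kappa\eps/R\}$, such that $h(x)=\mathsf P\{J:x\in J\}$ satisfies
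\begin{equation}\label{resolved}
h\Big(\frac{\eps}{\ell}+|V'|\Big)\le\frac R\delta\,V''\quad\text{almost everywhere.}
\end{equation}
Often a single interval suffices. For example, every $C^2$ trap is $\delta$-resolved with a $\delta$ that depends only on its rescaled profile $V(R\,\cdot)/\eps$. Our main result is the following.

\begin{theorem}\label{main}
For every $N\ge1$, every $c>0$ and every $\delta$-resolved trap,
\[
\Gamma\ge\frac{\delta^{3/2}}{C}\,\frac{\sqrt\eps}{R}.
\]
\end{theorem}

In the next two theorems $\delta$ is universal.

\begin{theorem}\label{examples}
We have $\Gamma\ge\sqrt\eps/(CR)$ in each of the following cases.
\begin{enumerate}
\item The trap is the moving average of an arbitrary convex function over intervals of length $\ell\ge\eps^{-1/2}$.
\item The trap is $V=\gamma|x|^k$, with $\gamma>0$ and $k\ge2$. In this case also $\Gamma\le3k\sqrt\eps/R$.
\end{enumerate}
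\end{theorem}

\begin{theorem}\label{box}
Confine the particles to $(0,L)$ by Dirichlet conditions, and let $V$ be convex and Lipschitz there, with $\min V=0$. Suppose that $V$ is monotone, or that $L\|V'\|_\infty<\kappa\eps$. Then, with $\rho=N/L$,
\[
\Gamma\ge\frac{\sqrt\eps}{CL}\ge\frac1{CL}\max\Big\{\frac1L,\ \min\{\sqrt{c\rho},\,\rho\}\Big\}.
\]
\end{theorem}

Up to constants, $\min\{\sqrt{c\rho},\rho\}$ is Lieb's speed of sound \cite{Lieb}. The theorem covers all affine potentials. For fixed $c$ and $L$, it also covers any given Lipschitz convex potential once $N$ is large.

We do not find the best constant in Theorem~\ref{main}. Nor can we treat sharp kinks, as in $V=|x|$, although we expect the same bound to hold for all convex traps. The Robin gap of a general convex domain is not addressed here.

Like the classical proofs \cite{BL,SWYY,AC}, ours starts from log-concavity, which we prove on $\mathcal C$ by Korevaar's method \cite{Kor}. For the homogeneous gas, log-concavity on the ordered sector appears in work of Huang and Zhu \cite{HZ}. The classical proofs use a lower bound on the smallest eigenvalue of $A=-\nabla^2\log\Psi$. We use instead the \emph{diagonal} entries of $A$, which are comparable to $\eps$ on average, and an identity for $\Gamma^2$ in which these entries act as an elastic modulus.

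The paper is organised as follows. Section~\ref{sec:prelim} deals with the regularity and log-concavity of the ground state. Section~\ref{sec:identity} contains the identity and the proof of Theorem~\ref{kohn}. In Section~\ref{sec:tech} we estimate the diagonal of $A$ by adding and removing a particle. Theorem~\ref{main} is proved in Section~\ref{sec:main}, and Theorems~\ref{examples} and~\ref{box} in Section~\ref{sec:ex}.

\section{Preliminary results}\label{sec:prelim}

Let $\Psi_1$ be a real symmetric eigenfunction with eigenvalue $E_N+\Gamma$. Set
\[
S=\frac c2\sum_{i<j}|x_i-x_j|,\qquad w=\log\Psi-S,\qquad f=\Psi_1/\Psi .
\]

\begin{lemma}\label{reg}
The functions $w$ and $f$ belong to $W^{3,s}_{\rm loc}(\R^N)$ for every $s<\infty$, and hence to $C^2(\R^N)$. The derivatives of $w$ up to order two grow at most polynomially, and those of $f$, multiplied by $\Psi$, decay exponentially. The same holds for the third derivatives, in the sense of $L^s$ norms on unit balls.
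\end{lemma}

\begin{proof}
We have $\Delta S=2c\sum_{i<j}\delta(x_i-x_j)$, and $|\nabla S|$ is constant. So $e^{-S}\Psi$ and $e^{-S}\Psi_1$ are symmetric weak solutions on $\R^N$ of equations of the form
\[
\Delta\phi+c\sum_{i<j}\sgn(x_i-x_j)(\partial_i-\partial_j)\phi=(U-\text{const})\phi .
\]
The coefficients are locally bounded, which gives $\phi\in W^{2,s}_{\rm loc}$. By symmetry, $(\partial_i-\partial_j)\phi$ vanishes on $\{x_i=x_j\}$. Its product with $\sgn(x_i-x_j)$ therefore has the same local $W^{1,s}$ norms, and so $\phi\in W^{3,s}_{\rm loc}$.

On balls of centre $x$ and radius $(1+|x|)^{-M}$, with $M$ large, these estimates and Harnack's inequality hold uniformly after rescaling. Since $U\to\infty$, the eigenfunctions decay exponentially \cite{Ag}. The remaining statements follow.
\end{proof}

The bounds in Lemma~\ref{reg} depend on $N$, but we use them only qualitatively. Write
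\[
p=\nabla\log\Psi,\qquad A=-\nabla^2w,\qquad g=\nabla f,\qquad F=\nabla^2f,
\]
and normalise $\av{|g|^2}=1$. In $\mathcal C$ the function $S$ is linear, so that $A=-\nabla p$, and
\begin{equation}\label{eqs}
\dv p+|p|^2=U-E_N,\qquad \Delta f+2p\cdot g=-\Gamma f .
\end{equation}
Call a vector field $Y$ on $\overline{\mathcal C}$ \emph{tangential} if $Y_i=Y_{i+1}$ wherever $x_i=x_{i+1}$. By symmetry $g$ is tangential, and the normal to each face is an eigenvector of both $A$ and $F$. Differentiating \eqref{eqs} gives
\[
\dv(\Psi^2A)=-\Psi^2\nabla U,\qquad \dv(\Psi^2F)=\Psi^2(2Ag-\Gamma g).
\]
Hence, for tangential $Y$ and scalar $\eta$, we have
\begin{align}
\av{A:\nabla Y}&=\av{\nabla U\cdot Y},\label{T}\\
\av{F:\nabla Y}&=\av{(\Gamma g-2Ag)\cdot Y},\label{B}\\
\av{g\cdot\nabla\eta}&=\Gamma\av{f\eta},\label{G}
\end{align}
with no boundary terms. Here the integrands are extended from $\mathcal C$ by symmetry. Lemma~\ref{reg} justifies these formulas for all the fields used below.

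\begin{lemma}\label{grad}
In $\overline{\mathcal C}$ we have $p_j-p_i\le c(j-i)$ for $i<j$, with equality where $x_i=x_j$.
\end{lemma}

\begin{proof}
In $\mathcal C$ we have $\partial_jS-\partial_iS=c(j-i)$. The equality therefore follows from the symmetry of $w$. For the inequality, we must show that $q=\nabla w$ lies in the cone $K=\{k_1\ge\dots\ge k_N\}$. Let $\Pi$ be the nearest-point projection onto $K$, and put $Y=q-\Pi q$.

If $q_i=q_{i+1}$ then $(\Pi q)_i=(\Pi q)_{i+1}$, since otherwise averaging these two entries would give a closer point of $K$. Thus $Y$ is tangential. Next, $Y\cdot k\le0$ for all $k\in K$, and $-\nabla U\in K$ because $V$ is convex. So $\nabla U\cdot Y\ge0$. Finally, $\mathrm{Id}-\Pi$ is firmly nonexpansive, so
\[
-A:\nabla Y=\sum_j\partial_jq\cdot\partial_jY\ge|\nabla Y|^2 .
\]
Now \eqref{T} shows that $Y$ is constant. Being tangential, it is a multiple of $\one=(1,\dots,1)$. As $\pm\one\in K$, it is zero.
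\end{proof}

\begin{lemma}\label{concave}
The ground state is log-concave on $\mathcal C$; that is, $A\ge0$.
\end{lemma}

\begin{proof}
The ground states for $V+\tau x^2$ converge to $\Psi$ in $L^2$ as $\tau\downarrow0$, so we may assume that $V$ is strictly convex. Let $v=\log\Psi$, $\psi=\Psi^{-1/2}$ and $\mathcal L=\Delta+2p\cdot\nabla$. By \eqref{eqs},
\[
\mathcal L\psi=-\tfrac12\psi\big(U-E_N+\tfrac12|p|^2\big),
\]
which is bounded above and tends to $-\infty$ at infinity. For $\tau>0$ consider
\[
Z_\tau(x,y)=v(x)+v(y)-2v(z)-\tau\psi(x)-\tau\psi(y),\qquad z=\tfrac12(x+y).
\]
Since $\psi$ grows exponentially and $v$ polynomially, $Z_\tau$ attains a maximum on $\overline{\mathcal C}\times\overline{\mathcal C}$, at $(x,y)$ say.

Suppose that $x\in\partial\mathcal C$, and let $x_i=\dots=x_j$ be a maximal block of equal coordinates, with $i<j$. Moving $x$ in the direction $e_j-e_i$ keeps it in $\overline{\mathcal C}$. By Lemma~\ref{grad}, the derivative of $Z_\tau$ in this direction is at least $\frac\tau2\psi(x)c(j-i)>0$, which is impossible. So $x$ and $y$ are interior points.

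It follows that $p(x)-p(z)=\tau\nabla\psi(x)$, and similarly for $y$. Translating $x$ and $y$ together gives
\[
\Delta v(x)+\Delta v(y)-2\Delta v(z)\le\tau\Delta\psi(x)+\tau\Delta\psi(y).
\]
Using \eqref{eqs} and $|p(x)|^2-|p(z)|^2\le2p(x)\cdot(p(x)-p(z))$, we obtain
\[
0\le U(x)+U(y)-2U(z)\le\tau\mathcal L\psi(x)+\tau\mathcal L\psi(y).
\]
Thus $x$ and $y$ remain in a compact set as $\tau\downarrow0$, and $|x-y|\to0$ by strict convexity. Therefore $\limsup_{\tau\downarrow0}\max Z_\tau\le0$, and $v$ is concave.
\end{proof}

\section{Gap estimates for uniformly convex traps}\label{sec:identity}

The following identity is Bochner's formula taken one order further.

\begin{lemma}\label{identity}
We have
\begin{equation}\label{I}
\frac{\Gamma^2}4=\av{\tr(FAF)}+\frac12\av{\nabla^2U(g,g)}+\Big\langle\Big|Ag-\frac\Gamma2g\Big|^2\Big\rangle .
\end{equation}
Consequently,
\begin{equation}\label{small}
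\av{\tr(FAF)}\le\frac{\Gamma^2}4,\qquad \av{\nabla^2U(g,g)}\le\frac{\Gamma^2}2,\qquad \av{|F|^2}\le\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
The fields $Fg$, $Ag$ and $fg$ are tangential. Add \eqref{T} with $Y=Fg$ to \eqref{B} with $Y=Ag$. As third derivatives are symmetric, this gives
\[
\av{2\tr(FAF)+g\cdot\nabla(A:F)}=\av{\nabla U\cdot Fg+\Gamma A(g,g)-2|Ag|^2}.
\]
Using \eqref{G}, then \eqref{T} with $Y=fg$, and then \eqref{G} again, we find
\begin{align*}
\av{g\cdot\nabla(A:F)}=\Gamma\av{f\,A:F}&=\Gamma\av{f\,\nabla U\cdot g}-\Gamma\av{A(g,g)}\\
&=\av{\nabla^2U(g,g)+\nabla U\cdot Fg-\Gamma A(g,g)}.
\end{align*}
Substituting and completing the square gives \eqref{I}. Each term on its right is non-negative, by Lemma~\ref{concave} and the convexity of $V$. The last bound in \eqref{small} is \eqref{B} with $Y=g$.
\end{proof}

We also need the standard sum-rule bound in the opposite direction.

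\begin{lemma}\label{upper}
We have $\Gamma^2\le2\av{V''(x_1)}$.
\end{lemma}

\begin{proof}
Let $G=\one\cdot p$ and $X=\one\cdot x$. Integration by parts gives $\av{G\eta}=-\frac12\av{\one\cdot\nabla\eta}$, so $\av G=0$ and $\av{GX}=-N/2$. Since $\nabla G=-A\one$, formula \eqref{T} with $Y=G\one$ gives $\av{|\nabla G|^2}=\frac N2\av{V''(x_1)}$. The variational characterisation of $\Gamma$, applied to $G$ and to $X$, now yields
\[
\frac{N^2}4\le\av{G^2}\av{(X-\av X)^2}\le\frac{N^2}{2\Gamma^2}\av{V''(x_1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kohn}]
By \eqref{small}, $\Gamma^2\ge4\omega^2$. If $V=\omega^2x^2$, Lemma~\ref{upper} gives the reverse inequality.
\end{proof}

\section{Adding and removing a particle}\label{sec:tech}

We now work on all of $\R^N$ and single out the first particle. The symbols $V$, $V'$, $V''$ inside an average are evaluated at $x_1$. Throughout this section $u$ is a locally Lipschitz function, \emph{not necessarily symmetric}, such that $u\Psi$ and $|\nabla u|\Psi$ decay exponentially. With $\Phi=u\Psi$, put
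\[
\mathcal I(u)=\sum_{k\ge2}\int_{\R^N}\delta(x_1-x_k)\Phi^2,\qquad T(u)=\int_{\R^N}(\partial_1\Phi)^2+2c\,\mathcal I(u).
\]
Thus $T$ is the kinetic and interaction energy of the first particle. Recall the ground state representation
\begin{equation}\label{gsr}
q_N(u\Psi)=E_N\av{u^2}+\av{|\nabla u|^2}.
\end{equation}

Given $\ell>0$, let $n=\lceil1/(c\ell)\rceil$. Let $d(x)$ be the distance from $x_1$ to the $n$-th nearest of $x_2,\dots,x_N$, with $d=\infty$ if $n\ge N$. When finite, $d$ is Lipschitz with constant $2$. The first lemma is a local exclusion estimate in the spirit of \cite{LPS}.

\begin{lemma}\label{crowd}
We have $\av{u^2\,1_{\{d<2\ell\}}}\le16\ell^2\,T(u)$.
\end{lemma}

\begin{proof}
Fix $x_2,\dots,x_N$ and regard $\Phi$ as a function of $t=x_1$. Where $d<2\ell$, at least $n$ of the points $x_k$ lie within $2\ell$ of $t$. Comparing $\Phi(t)$ with the values at these points and averaging gives
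\[
\Phi(t)^2\le\frac2n\sum_{k\ge2,\ |x_k-t|<2\ell}\Phi(x_k)^2+4\ell\int_{t-2\ell}^{t+2\ell}(\Phi')^2 .
\]
Now integrate in all the variables, and use $1/n\le c\ell$.
\end{proof}

Let $\mu_N=E_{N+1}-E_N$, where $E_0=0$.

\begin{lemma}\label{addremove}
We have
\begin{align}
T(u)+\av{Vu^2}&\le\mu_{N-1}\av{u^2}+\av{|\nabla u|^2},\label{remove}\\
\mu_N\av{u^2}&\le C\big(T(u)+\av{Vu^2}+\av{|\nabla u|^2}\big).\label{add}
\end{align}
\end{lemma}

\begin{proof}
As in \cite{HO}, we bound the energy of the last $N-1$ particles below by $E_{N-1}$, for each fixed $x_1$. With \eqref{gsr} this gives \eqref{remove}. In particular $\mu:=\mu_N>0$.

For \eqref{add}, let $\ell=(C_0/\mu)^{1/2}$, where the universal constant $C_0$ is chosen below. Let the interval $\{V\le\mu/4\}$ have midpoint $x_*$ and length $r$. Since $\|\phi\|_\infty^2\le\|\phi\|_2\|\phi'\|_2$ on $\R$, we have
\[
\int\phi^2\le\frac8\mu\int V\phi^2+r^2\int(\phi')^2 .
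\]
If $r<4\ell$, this inequality in the variable $x_1$ proves \eqref{add}.

Suppose then that $r\ge4\ell$. Choose cutoffs $\chi_\pm$, depending on $d$ and $x_1$, such that:
\begin{itemize}
\item $\chi_+^2+\chi_-^2\le1$, with equality where $d\ge2\ell$, and $|\nabla\chi_\pm|\le C/\ell$;
\item $\chi_\pm=0$ where $d\le\ell$, and also where $\pm(x_1-x_*)\ge\ell$.
\end{itemize}
Put $u_\pm=\chi_\pm u$. We insert a new particle $y$ just to the right of $x_1$, by means of the trial function
\[
\Xi(x,y)=u_+(x)\Psi(x)\sqrt{2/\ell}\,\sin\big(\pi(y-x_1)/\ell\big)\,1_{[x_1,x_1+\ell]}(y).
\]
It need not be symmetric, because $E_{N+1}$ is the minimum of $q_{N+1}$ over all normalised functions.

The new factor adds $2\pi^2/\ell^2$ to the kinetic energy per unit mass; there is no cross term, as it has constant norm in $y$. It vanishes at $y=x_1$. Where $u_+\ne0$, at most $n-1<1/(c\ell)$ other particles lie in $[x_1,x_1+\ell]$, so the added interaction energy is at most $4/\ell^2$. Also $x_1\le y\le x_*+2\ell$, so $V(y)\le V(x_1)+\mu/4$ by convexity. From \eqref{gsr} and $q_{N+1}(\Xi)\ge E_{N+1}\|\Xi\|_2^2$ we get
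\[
\mu\av{u_+^2}\le\av{|\nabla u_+|^2}+\av{Vu_+^2}+\big(\mu/4+24/\ell^2\big)\av{u_+^2}.
\]
The same holds for $u_-$, by inserting the particle on the left. Adding the two inequalities and using Lemma~\ref{crowd}, we obtain
\[
\mu\av{u^2}\le2\av{|\nabla u|^2}+\av{Vu^2}+\big(\mu/4+C_1/\ell^2\big)\av{u^2}+16\mu\ell^2T(u),
\]
where $C_1$ is universal and independent of $C_0$. The choice $C_0=4C_1$ gives \eqref{add}.
\end{proof}

\begin{lemma}\label{scales}
We have $\mu_N\ge\eps$, $\mu_{N-1}\le C\eps$ and $R\sqrt\eps\ge\frac14$.
\end{lemma}

\begin{proof}
By symmetry,
\begin{equation}\label{perparticle}
E_N/N\le T(1)+\av V\le2E_N/N .
\end{equation}
So \eqref{remove} with $u=1$ gives $E_N/N\le\mu_{N-1}$ for every $N$. Hence $E_N/N$ is non-decreasing in $N$, and $\mu_N\ge E_{N+1}/(N+1)\ge\eps$.

For $N\ge2$, apply \eqref{add} and \eqref{perparticle} to $N-1$ particles, with $u=1$. This gives $\mu_{N-1}\le CE_{N-1}/(N-1)\le C\eps$. For $N=1$ we have $\mu_0=\eps$.

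Finally, the one-particle ground state $\phi$ has energy $E_1\le\eps$. So $\|\phi\|_\infty^2\le\sqrt\eps$, and at least half of its mass lies in $\{V\le2\eps\}$. By convexity that set has length at most $2R$.
\end{proof}

We can now show that $a=A_{11}\ge0$ is comparable to $\eps$, up to the potential and the energy of the weight.

\begin{lemma}\label{diag}
We have
\begin{align}
\av{(a+V)u^2}&\le C\eps\av{u^2}+4\av{|\nabla u|^2},\label{U}\\
\eps\av{u^2}&\le C\big(\av{(a+V)u^2}+\av{|\nabla u|^2}\big).\label{L}
\end{align}
\end{lemma}

\begin{proof}
On $\R^N$ we have $\partial_1p_1=-a+c\sum_{k\ge2}\delta(x_1-x_k)$. Expanding $(\partial_1\Phi)^2$ and integrating by parts gives
\[
\av{au^2}+\av{(\partial_1u)^2}=\int(\partial_1\Phi)^2+c\,\mathcal I(u)+\av{p_1^2u^2}.
\]
Moreover $\av{p_1^2u^2}\le2\int(\partial_1\Phi)^2+2\av{(\partial_1u)^2}$. Therefore
\[
\av{au^2}\le3T(u)+\av{|\nabla u|^2},\qquad T(u)\le2\av{au^2}+2\av{|\nabla u|^2}.
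\]
Combine these with Lemmas~\ref{addremove} and~\ref{scales}.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:main}

After scaling and translating, we may assume that $R=1$ and $V(0)=0$. Then $\sqrt\eps\ge\frac14$, and by convexity
\begin{equation}\label{Vbounds}
V(x)\le|x|\,|V'(x)|,\qquad |V'(x)|\ge\eps\ \text{ for }|x|\ge1 .
\end{equation}
We may also assume that $\Gamma\le\eps$, since otherwise $\Gamma\ge\sqrt\eps/4$.

Let $\varphi=\sqrt N\,\partial_1f$, and write $[k]=\av{k\varphi^2}$. Functions of one variable inside these brackets are evaluated at $x_1$. By symmetry and \eqref{small},
\begin{equation}\label{phi}
[1]=1,\qquad \av{|\nabla\varphi|^2}\le\Gamma,\qquad [V'']\le\Gamma^2/2 .
\end{equation}
In particular, \eqref{U} gives $[a]\le C\eps$.

\subsection*{A lower bound for the pressure}
Let $\theta$ be $1$-Lipschitz, with $\theta=0$ on $[-1,1]$, $\theta=1$ outside $[-2,2]$, and $0\le\theta\le1$. By \eqref{U} with $u=\theta(x_1)\varphi$, and by \eqref{Vbounds},
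\[
[(a+V)\theta^2]\le C\eps\,[1_{\{|x|\ge1\}}]+8\Gamma\le C[|V'|]+8\Gamma .
\]
On $[-2,2]$ we have $V\le2|V'|$. So \eqref{L} with $u=\varphi$ gives
\begin{equation}\label{pressure}
\eps\le C\big([a\,1_{[-2,2]}]+[|V'|]+\Gamma\big).
\end{equation}

\subsection*{A balance of forces}
Let $m:\R\to\R$ be bounded and Lipschitz. The field $Y_j=m(x_j)g_j^2$ is tangential, and for this field \eqref{T} reads
\[
[mV']-[m'a]=2\sum_j\av{m(x_j)\,g_j\,A(e_j,Fe_j)} .
\]
Since $A\ge0$, we have $A(e_j,Fe_j)^2\le A_{jj}\,A(Fe_j,Fe_j)$. Also $\sum_jA(Fe_j,Fe_j)=\tr(FAF)$. The Cauchy--Schwarz inequality and \eqref{small} therefore give
\begin{equation}\label{balance}
[mV']-[m'a]\le\|m\|_\infty\,[a]^{1/2}\,\Gamma\le C\|m\|_\infty\,\Gamma\sqrt\eps .
\end{equation}

\subsection*{The choice of $m$}
Let $J=[b,b+\ell]$ be an interval meeting $\{|V'|\le\kappa\eps\}$. Put
\[
\theta_J(x)=\frac2{\sqrt\ell}\sin\frac{\pi(x-b)}\ell\,1_J(x),\qquad\text{so that}\quad\int\theta_J^2=2,
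\]
and define
\[
m(x)=-\int_0^x1_{[-2,2]}-3+3\int_{-\infty}^x\theta_J^2 .
\]
Then $|m|\le5$ and $-m'=1_{[-2,2]}-3\theta_J^2$. To the right of $J$ we have $m\ge1$ and $V'\ge-\kappa\eps$. To the left we have $m\le-1$ and $V'\le\kappa\eps$. Hence
\[
mV'\ge|V'|-6\kappa\eps-6|V'|1_J\quad\text{on }\R .
\]
Moreover, \eqref{U} with $u=\theta_J(x_1)\varphi$ gives
\[
[a\theta_J^2]\le C\big(\eps\ell^{-1}+\ell^{-3}\big)[1_J]+C\Gamma/\ell .
\]
Inserting these bounds into \eqref{balance}, and the result into \eqref{pressure}, we find
\[
\eps\le C_2\Big(\kappa\eps+\Gamma\sqrt\eps+\Gamma+\Gamma/\ell+\big[(|V'|+\eps\ell^{-1}+\ell^{-3})1_J\big]\Big).
\]
The constant $C_2\ge1$ is universal and does not depend on $\kappa$. We fix $\kappa=1/(2C_2)$ and absorb the first term.

Now take $\ell$ and $\mathsf P$ as in \eqref{resolved}, so that $\ell^{-1}\le\sqrt\eps/\delta$. Averaging over $J$ with respect to $\mathsf P$, and then using \eqref{resolved} and \eqref{phi}, we obtain
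\[
\eps\le\frac C\delta\,\Gamma\sqrt\eps+\frac C{\delta^2}\big[h\,(|V'|+\eps/\ell)\big]\le\frac C\delta\,\Gamma\sqrt\eps+\frac C{\delta^3}\,\Gamma^2 .
\]
Thus $\Gamma\ge\delta^{3/2}\sqrt\eps/C$. \qed

\section{Proofs of Theorems~\ref{examples} and~\ref{box}}\label{sec:ex}

\begin{proof}[Proof of Theorem~\ref{examples}]
We scale so that $R=1$, and verify \eqref{resolved} with a universal $\delta$.

(1) Let $V(x)=\ell^{-1}\int_{x-\ell/2}^{x+\ell/2}V_0$, with $V_0$ convex. For every positive integer $j$, the trap is also a moving average over intervals of length $\ell/j$, namely of a mean of translates of $V_0$. By Lemma~\ref{scales} we may thus assume that $\frac18\eps^{-1/2}\le\ell\le1$.

For $|s|\le\kappa\eps$, let $J_s$ be the interval of length $\ell$ centred at a point where $s$ is a subgradient of $V_0$. Such a point exists by \eqref{Vbounds}, and $V'$ takes the value $s$ somewhere in $J_s$. Let $\mathsf P$ be the law of $J_s$ when $s$ is uniformly distributed.

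For almost every $x$, the interval $[V_0'(x-\ell/2),V_0'(x+\ell/2)]$ has length $\ell V''(x)$. It contains $V'(x)$, and it contains $s$ whenever $x\in J_s$. Therefore $h\le\ell V''/(2\kappa\eps)$, and $|V'|\le\kappa\eps+\ell V''$ wherever $h>0$. It follows that
\[
h\,(\eps/\ell+|V'|)\le\Big(\frac1{2\kappa}+\frac32\Big)V''.
\]

(2) Here $V=\eps|2x|^k$. Choose $b\in(0,\frac12]$ with $V'(b)=\kappa\eps$. On $J=[b,b+1]$ we have $V'\ge\kappa\eps$ and $V''=(k-1)V'/x\ge\frac23V'$. So \eqref{resolved} holds for this single interval, with $\delta$ independent of $k$.

For the upper bound, note that $V''=4k(k-1)\eps\,(V/\eps)^{1-2/k}$ and $\av V\le\eps$. Lemma~\ref{upper} and Jensen's inequality give $\Gamma^2\le8k(k-1)\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{box}]
Let $R=|\{x\in[0,L]:V(x)\le\eps\}|\le L$. After a reflection if necessary, either hypothesis gives $V'(L^-)<\kappa\eps/R$. Extend $V$ affinely to $\R$, mollify it at scale $1/j$, add $j\operatorname{dist}(x,[0,L])^2$, and subtract the minimum. Call the resulting trap $V_j$.

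The mollification and the subtracted constant are uniformly small perturbations. By monotone convergence of quadratic forms, $\eps_j\to\eps$ and $\Gamma_j\to\Gamma$. Also $R_j\to R$. For large $j$, the interval $J=[L,L+R_j]$ meets $\{|V_j'|\le\kappa\eps_j/R_j\}$, and on it
\[
V_j''\ge2j,\qquad |V_j'|\le\|V'\|_\infty+2jR_j .
\]
So $V_j$ is $\frac14$-resolved for large $j$. Theorem~\ref{main} gives $\Gamma\ge\sqrt\eps/(CR)\ge\sqrt\eps/(CL)$.

It remains to bound $\eps$ from below. Clearly $\eps\ge\pi^2/L^2$. Let $\ell=\max\{8/\rho,\sqrt{8/(c\rho)}\}$. We claim that $\eps\ge1/(64\ell^2)$, and for this we may assume that $\ell\le L$.

Cover $[0,L]$ by at most $2L/\ell$ intervals of length $\ell$. A particle whose $n$-th nearest neighbour is at distance at least $2\ell$ lies in one of these intervals which holds at most $n$ particles. The number of such particles is therefore at most
\[
\Big(1+\frac1{c\ell}\Big)\frac{2L}\ell\le\frac N2 .
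\]
By symmetry, $\av{1_{\{d<2\ell\}}}\ge\frac12$. Lemma~\ref{crowd} and \eqref{perparticle} apply to the Dirichlet ground state extended by zero. They give $\frac12\le32\ell^2\eps$, as claimed.
\end{proof}

\end{document}
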